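\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\hO}{\widehat{\Omega}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\newcommand{\format}{O_{\cF}(1)}
\newcommand{\comp}{\poly_{\cF}(D)}
\newcommand{\rcomp}{\poly_{\cF}(D,r)}
\newcommand{\Pf}{\R_{\mathrm{Pfaff}}}
\newcommand{\rPf}{\R_{\mathrm{rPfaff}}}

\title[A polynomial Yomdin--Gromov Lemma]{The Yomdin--Gromov Algebraic Lemma with polynomial dependence on the order of smoothness}
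\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a sharply o-minimal structure with sharp cylindrical decomposition and sharp derivatives, cylindrical $C^r$-parametrizations can be chosen with size and degree polynomial in $r$ and with format independent of $r$. This proves a conjecture of Novikov and Zack.

We also show that these hypotheses pass to o-minimal structures generated by limits of sets of bounded complexity. Consequently the structure generated by all unrestricted Pfaffian functions is sharply o-minimal, the parametrization theorem holds in it and in $\R_{\exp}$, and it satisfies Wilkie's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Yomdin--Gromov Algebraic Lemma}
Let $I=(0,1)$, let $\N$ be the set of positive integers, and write $\pi_k$ for the projection to the first $k$ coordinates. By $O_a(1)$ we mean a constant depending only on $a$, and by $\poly_a(b)$ a polynomial in $b$ depending only on $a$. Both may change between occurrences, and both may depend on the ambient structure.

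\begin{defn}
A $C^r$ function $f$ on an open cube is an \emph{$r$-function} if $|\partial^\alpha f|\le 1$ for all $|\alpha|\le r$. An \emph{$r$-map} is a map whose coordinates are $r$-functions.
\end{defn}

This is stronger than the condition $|\partial^\alpha f|\le\alpha!$ used in \cite{NZ}.

The lemma of Yomdin and Gromov \cite{Yom,Gro} covers a semialgebraic set $X\subset I^\ell$ by images of $r$-maps, whose number is bounded in terms of $\ell$, $r$ and the degree of $X$. Pila and Wilkie \cite{PW} extended it to o-minimal structures, and Binyamini and Novikov \cite{ALR} gave a cellular version. For diophantine applications one wants the number of maps to be polynomial both in the degree and in $r$.

The natural setting for this question is that of sharply o-minimal (\#o-minimal) structures \cite{Sharp}. There each definable set has a \emph{format} $\cF$ and a \emph{degree} $D$. The axioms are recalled in Section \ref{sec:prelim}, together with sharp cylindrical decomposition (\#CD) and sharp derivatives. The following was known.
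\begin{itemize}
\item For fixed $r$, bounds polynomial in $D$ were proved for restricted sub-Pfaffian sets in \cite{BJST}, and for \#o-minimal structures with \#CD in \cite{NZ}.
\item For power-subanalytic families, bounds polynomial in $r$, with no control of the dependence on the family, were proved in \cite{CPW}; see also \cite{VH}.
\item The bound $\comp\, r^{\dim X}$ was proved for semialgebraic sets in \cite{Cells}. Using \cite{BCN1}, Carmon \cite{Car} extended it to \emph{analytically generated} \#o-minimal structures. These proofs use holomorphic continuation. They do not cover $\R_{\exp}$, and as far as we know they do not cover the restricted Pfaffian structure $\rPf$.
\item Assuming \#CD and sharp derivatives, Binyamini, Novikov and Zack \cite[Lemma 2]{Wilkie} parametrize an $\epsilon$-dense subset of $X$ by $\poly_\cF(D,r,|\log\epsilon|)$ maps.
\end{itemize}

\subsection{Cylindrical Parametrizations and the Main Result}
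Cells and cylindrical decompositions are those of \cite{tame}. A cell of the form
\[
\Lambda\odot(a,b)=\{(\lambda,x):\lambda\in\Lambda,\ a(\lambda)<x<b(\lambda)\}
\]
will be called a \emph{band}, and $a,b$ its \emph{walls}. A decomposition is \emph{compatible} with a set if each of its cells lies inside the set or is disjoint from it.

A \emph{basic cell} is a product of intervals $I$ and points $\{\frac12\}$. (The point is $\{0\}$ in \cite{NZ}; our choice places basic cells inside the cube.) For the purpose of differentiation we drop the point factors. A map $\phi$ is \emph{cellular} if it is continuous and each $\phi_i$ is a function of $x_1,\dots,x_i$ that increases strictly in $x_i$.

\begin{defn}[\cite{NZ}]
A \emph{cylindrical parametrization} of a cylindrical decomposition $\Phi$ assigns to each $C\in\Phi$ a cellular map $\phi^C$ from the basic cell of the same type onto $C$, in such a way that $\phi^C_k=\phi^{C'}_k$ whenever $\pi_k(C)=\pi_k(C')$. It is a \emph{cylindrical $r$-parametrization} if all the $\phi^C$ are $r$-maps.
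\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $(\bS,\Omega)$ be \#o-minimal with \#CD and sharp derivatives, and let $\ell,r\in\N$. Let $\Phi$ be a cylindrical decomposition of $I^\ell$ into $N$ cells of format $\cF$ and degree $D$.

\smallskip\noindent
$S^*_\ell$: Some refinement $\Phi'$ of $\Phi$ with $\poly_\cF(D,N,r)$ cells has a cylindrical $r$-parametrization by maps of format $\format$ and degree $\rcomp$.

\smallskip\noindent
$F^*_\ell$: Suppose that we are also given functions $f_{C,j}:C\to I$ of format $\cF$ and degree $D$, for $C\in\Phi$ and $j$ in a finite set $J$. Then some refinement $\Phi'$ with $\poly_\cF(D,N,|J|,r)$ cells has a cylindrical $r$-parametrization by maps of format $\format$ and degree $\rcomp$, such that $f_{C,j}\circ\phi^{C'}$ is an $r$-function whenever $C'\subset C$ and $j\in J$.
\end{thm}

Novikov and Zack \cite[Theorem 1.19]{NZ} obtain size $\poly_{\cF,r}(D,N,|J|)$, format $O_{\cF,r}(1)$ and degree $\poly_{\cF,r}(D)$, without assuming sharp derivatives. There even the exponents depend on $r$. They conjecture \cite[Remark 1.21]{NZ} that sharp derivatives make the dependence on $r$ polynomial, and Theorem \ref{thm:main} confirms this. The exponent of $r$ that we obtain depends on $\cF$. We do not claim the exponent $\dim X$ known in the analytically generated case.

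\subsection{Unrestricted Pfaffian functions}
A \emph{Pfaffian chain} on an open box $B\subset\R^n$, possibly unbounded, is a sequence of analytic functions $f_1,\dots,f_p$ with $\partial f_i/\partial x_j=P_{ij}(x,f_1,\dots,f_i)$ for polynomials $P_{ij}$. A \emph{Pfaffian function} is a polynomial $Q(x,f_1,\dots,f_p)$. We say that it has \emph{complexity} $(\cF,D)$ if $n+p\le\cF$ and $Q$ and the $P_{ij}$ have degree at most $D$. The structure $\Pf$ generated by all Pfaffian functions is o-minimal \cite{Wil99,Spe}. Their restrictions to boxes with compact closure in $B$ generate $\rPf$.

The hypotheses of Theorem \ref{thm:main} hold in $\rPf$, by \cite{BV} and \cite[Section 3]{Wilkie}. We prove that they also hold without restricting the functions.

\begin{thm}\label{thm:pfaff}
Let $\bS'$ be the expansion of the real field generated by any collection of Pfaffian functions, for instance $\R_{\exp}$ or $\Pf$. Then $\bS'$ has an FD-filtration that is \#o-minimal and has \#CD and sharp derivatives. In it, each $\bS'$-definable Pfaffian function of complexity $(\cF,D)$ has format $\format$ and degree $\comp$. In particular, Theorem \ref{thm:main} holds in $\bS'$.
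\end{thm}

Binyamini, Carmon and Novikov \cite{BCN2} recently proved sharp o-minimality for the expansion by $\exp$ of an analytically generated structure that contains the restricted exponential. Their proof uses a preparation theorem specific to $\exp$. It also describes definable functions by terms, which our argument does not. For general Pfaffian functions, effective bounds were known \cite{BS}, but to our knowledge sharp o-minimality was not.

\subsection{Applications of the Main Result}
The first application removes $\epsilon$ from \cite[Lemma 2]{Wilkie}.

\begin{cor}
Work in a structure as in Theorem \ref{thm:main}, for instance $\rPf$, $\R_{\exp}$ or $\Pf$. Let $X\subset I^\ell$ and $f_1,\dots,f_q:X\to I$ have format $\cF$ and degree $D$. Then $X$ is the disjoint union of the images of $\poly_\cF(D,q,r)$ cellular $r$-maps $\phi$, of format $\format$ and degree $\rcomp$, such that every $f_j\circ\phi$ is an $r$-function.
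\end{cor}
\begin{proof}
Apply $F^*_\ell$ to a decomposition compatible with $X$ given by \#CD, and keep the cells contained in $X$.
\end{proof}

The second is Wilkie's conjecture for $\Pf$. Let $X^{\mathrm{tran}}$ be $X$ with all its connected semialgebraic subsets of positive dimension removed. Let $X^{\mathrm{tran}}(g,H)$ be the set of its algebraic points of degree at most $g$ and multiplicative height at most $H$.

\begin{cor}
If $X$ is definable in $\Pf$ with format $\cF$ and degree $D$, then
\[
|X^{\mathrm{tran}}(g,H)|\le\poly_\cF(D,g,\log H).
\]
\end{cor}
\begin{proof}
By \cite[Theorem 1]{Wilkie} this bound holds in every \#o-minimal structure with \#CD and sharp derivatives. Apply Theorem \ref{thm:pfaff}.
\end{proof}

The cases of $\rPf$ and $\R_{\exp}$ are due to \cite{Wilkie}. For $\R_{\exp}$, the polynomial dependence on $D$ is due to \cite{BCN2}.

\subsection{Structure of this paper}
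The proof in \cite{NZ} changes variables once for each derivative to be bounded, and every change raises the format. We change variables only $O_\ell(1)$ times. To gain control in one more variable $x$, we first bound the derivatives that have order one in $x$. After cutting, and with no further reparametrization, the derivatives of order $j$ in $x$ then grow at most like the power $1-j$ of the distance to the cuts. A single substitution $x=t^r$ bounds all of them.

Several ingredients come from earlier work. Testing a derivative along a curve where it is nearly maximal goes back to \cite{Gro,PW}, and is used in \cite{ALR,NZ,Wilkie}. Bounds in terms of the distance to the cuts are the basis of the $\epsilon$-covers in \cite{Wilkie}. The use of a single power substitution is due to Wilkie \cite{Notes} in dimension one, and appears in \cite{CPW} for prepared functions.

Section \ref{sec:prelim} collects facts about sharp structures. Section \ref{sec:atlas} explains how to compose cylindrical parametrizations, and states family versions $S_{\ell,k}$ and $F_{\ell,k}$ of the main result. Sections \ref{sec:S} and \ref{sec:F} prove them, following the induction scheme of \cite{NZ}. Section \ref{sec:limits} proves Theorem \ref{thm:pfaff}.

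\section{Preliminary results for Sharp Structures}\label{sec:prelim}

\subsection{Definition of sharply o-minimal structures}
Let $\bS$ be an o-minimal expansion of the real field. An \emph{FD-filtration} is a family $\{\Omega_{\cF,D}\}_{\cF,D\in\N}$ of collections of definable sets that increases in both indices and exhausts the definable sets. Members of $\Omega_{\cF,D}$ have format $\cF$ and degree $D$. Functions are identified with their graphs. We use the axioms of \cite{NZ,Wilkie}.

\begin{defn}\label{def:sharp}
The pair $(\bS,\Omega)$ is \emph{\#o-minimal} if the following hold.
\begin{enumerate}
\item A subset of $\R$ in $\Omega_{\cF,D}$ has at most $P_\cF(D)$ components, where $P_\cF$ is a polynomial.
\item If $X\subset\R^n$ is in $\Omega_{\cF,D}$, then $n\le\cF$, and $\R\times X$, $X\times\R$, $\R^n\setminus X$ and $\pi_{n-1}(X)$ are in $\Omega_{\cF+1,D}$.
\item If finitely many $X_i\subset\R^n$ are in $\Omega_{\cF,D_i}$ and $D=\sum D_i$, then $\bigcup X_i\in\Omega_{\cF,D}$ and $\bigcap X_i\in\Omega_{\cF+1,D}$.
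\item The zero set of a polynomial of degree at most $D$ on $\R^n$ is in $\Omega_{n,D}$.
\end{enumerate}
It has \emph{\#CD} if any $s$ subsets of $I^n$ in $\Omega_{\cF,D}$ admit a compatible cylindrical decomposition of $I^n$ into $\poly_\cF(D,s)$ cells of format $\format$ and degree $\comp$.

It has \emph{sharp derivatives} if for every $f:\R^n\to\R$ in $\Omega_{\cF,D}$ and every $\alpha$, the function $\partial^\alpha f$ has format $\format$ and degree $\poly_\cF(D,|\alpha|)$. Here the domain of $\partial^\alpha f$ is the largest open set on which $f$ is $C^{|\alpha|}$.
\end{defn}

A semialgebraic increasing bijection $\R\to I$ shows that \#CD for $I^n$ and for $\R^n$ are equivalent. In \cite{Sharp} the axioms above are called weakly sharp. It is shown there that under \#CD they agree with a stronger variant, up to equivalence of filtrations.

Until the end of Section \ref{sec:F} we fix a structure as in Theorem \ref{thm:main}, and $r\in\N$. The input of each construction consists of $s$ objects of format $\cF$ and degree $D$.

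\begin{defn}
A set or map is \emph{controlled} if it has format $\format$ and degree $\rcomp$. A finite collection is \emph{controlled} if its members are controlled and their number is $\poly_\cF(D,r,s)$.
\end{defn}

Thus degrees may not depend on $s$. If a construction has controlled output, then so has any chain of $\format$ such constructions. All ambient dimensions are $\format$.

We use the following consequences of the axioms freely; see \cite[Section 2.3]{Wilkie}.
\begin{itemize}
\item A first-order formula of length $\format$ with controlled predicates defines a controlled set. The bounds do not depend on real constants in the formula. This covers compositions, inverses, suprema, limits, first derivatives, walls of cells and extensions by zero.
\item Unions and intersections of $\rcomp$ controlled sets are controlled.
\item (Sharp definable choice.) A family of nonempty sets with controlled total space has a controlled section.
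\end{itemize}

\subsection{Smoothing}
\begin{lem}\label{lem:smooth}
Let $g:I^n\to\R$ be controlled. Then $I^n$ has a partition into $\rcomp$ controlled sets $X$ such that each $g|_X$ extends to a $C^r$ function on an open subset of $\R^n$.
\end{lem}
We call it a \emph{smoothing partition} of $g$.
\begin{proof}
Let $Y\subset I^n$ be controlled of dimension $d$, and divide it into cells by \#CD. If $d=0$, these cells have the required property. Otherwise, for each cell $C$ of dimension $d$, let $p$ be a coordinate projection mapping $C$ homeomorphically onto an open subset of $\R^d$. Let $U\subset p(C)$ be the largest open set on which $\tilde g=g\circ(p|_C)^{-1}$ is $C^r$. It is controlled by sharp derivatives, and $\dim(p(C)\setminus U)<d$ by o-minimality. On $C\cap p^{-1}(U)$ the function $g$ agrees with $\tilde g\circ p$, which is $C^r$ on $p^{-1}(U)$.

After these sets are removed, the rest of $Y$ is controlled and has dimension less than $d$. Starting from $Y=I^n$, we finish in $n+1$ rounds.
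\end{proof}

\subsection{Sharpness of derivatives in families}
\begin{lem}\label{lem:family}
Let $g:I^k\times I^\ell\to\R$ be controlled, and suppose that $g(\lambda,\cdot)$ is $C^r$ for every $\lambda\in I^k$. Then for $|\alpha|\le r$ the function $(\lambda,z)\mapsto\partial_z^\alpha g(\lambda,z)$ is controlled on all of $I^{k+\ell}$.
\end{lem}
\begin{proof}
Let $Y\subset I^k$ be controlled of dimension $d$, and divide it into cells by \#CD. Identify a cell $\Lambda$ of dimension $d$ with an open subset of $\R^d$ by a coordinate projection. Let $U\subset\Lambda\times I^\ell$ be the largest open set on which $g$ is $C^r$ in all $d+\ell$ variables. By sharp derivatives, $U$ and $\partial_z^\alpha g|_U$ are controlled.

The complement of $U$ has dimension less than $d+\ell$. Hence the fiber $U_\lambda$ is dense in $I^\ell$ for $\lambda$ outside a controlled set of dimension less than $d$. For such $\lambda$, the graph of $\partial_z^\alpha g(\lambda,\cdot)$ is the closure in $I^\ell\times\R$ of its part over $U_\lambda$. This is a first-order description. So the derivative is controlled over $Y$ minus a controlled set of smaller dimension. Starting from $Y=I^k$, we finish in $k+1$ rounds.
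\end{proof}

\begin{rem}\label{rem:mono}
For a controlled $h:I^k\times I\to\R$, let $Z(h)$ be the set of $(\lambda,x)$ such that $x$ has no neighborhood on which $h(\lambda,\cdot)$ is $C^1$ with derivative of constant sign ($+$, $0$ or $-$). This set is controlled. Its fibers over $I^k$ are finite by o-minimality, so they have $\rcomp$ points. On an interval that misses $Z(h)_\lambda$, the function $h(\lambda,\cdot)$ is $C^1$ and monotone.
\end{rem}

\section{Atlases}\label{sec:atlas}

\subsection{Atlases and their composition}
In \cite{NZ}, cylindrical parametrizations are composed as morphisms of forts. Since our bounds are polynomial in the number of functions, we can instead refine all charts at once by a single parametrization of the cube.

\begin{defn}
The only \emph{atlas} of the point $I^0$ consists of the identity map. An atlas of $I^n$ is built from an atlas of $I^{n-1}$, its \emph{base}, as follows. For each chart $\phi:B\to I^{n-1}$ of the base, choose
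\begin{itemize}
\item continuous definable functions $0=a_0<a_1<\dots<a_p=1$ on $B$;
\item continuous definable functions $\theta_1,\dots,\theta_p$ on $B\times I$, such that $\theta_i(z,\cdot)$ is an increasing bijection from $I$ onto $(a_{i-1}(z),a_i(z))$.
\end{itemize}
The charts over $\phi$ are the maps $(\phi,a_i)$ on $B\times\{\frac12\}$ for $0<i<p$, and the maps $(\phi,\theta_i)$ on $B\times I$.
\end{defn}

\begin{rem}\label{rem:inverse}
Let $h(z,x)$ be continuous on a band and strictly increasing in $x$. Then the solution $x$ of $h(z,x)=c$ is continuous in $(z,c)$ wherever it exists. Indeed, inequalities $h(z,x')<c<h(z,x'')$ persist under small changes of $(z,c)$.
\end{rem}

By this remark and induction on $n$, each chart is a cellular homeomorphism from a basic cell onto a cell of the same type. These cells form a cylindrical decomposition of $I^n$, and the atlas is a cylindrical parametrization of it. We apply the words \emph{compatible} and \emph{refines} to an atlas through this decomposition. An atlas is \emph{centered} if it is compatible with all the hyperplanes $\{x_i=\frac12\}$.

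We need three constructions.
\begin{enumerate}
\item \emph{Stacking.} Let $\Phi$ be a cylindrical decomposition of $I^n$, and take as base an atlas that refines $\pi_{n-1}(\Phi)$. Let the $a_i$ be the pullbacks of the walls of $\Phi$. Any choice of the $\theta_i$ then gives an atlas refining $\Phi$. The \emph{affine} choice is $\theta_i=(1-t)a_{i-1}+ta_i$. Making this choice at every level gives the \emph{natural atlas} of $\Phi$, which is controlled if $\Phi$ is.
\item \emph{Products.} The maps $\phi\times\psi$, with $\phi$ and $\psi$ taken from two atlases, form an atlas. It is centered if both factors are.
\item \emph{Linear subdivision.} For even $d$, let $L_d$ be the natural atlas of the grid of mesh $1/d$ in $I^n$. It is centered, and has $(2d-1)^n$ charts of format and degree $O_n(1)$.
\end{enumerate}

\begin{lem}\label{lem:compose}
Let $\cA,\cB$ be centered atlases of $I^n$. Then
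\[
\cA\circ\cB:=\{\phi\circ\psi:\ \phi\in\cA,\ \psi\in\cB,\ \operatorname{im}\psi\subset\operatorname{dom}\phi\}
\]
is a centered atlas refining $\cA$. It is controlled if $\cA$ and $\cB$ are.
\end{lem}
\begin{proof}
By induction on $n$, the composition of the two bases is an atlas. Let $\phi'\circ\psi'$ be one of its charts. Let $a_i,\theta_i$ be the data of $\cA$ over $\phi'$, and let $b_j,\eta_j$ be the data of $\cB$ over $\psi'$.

Since $\cB$ is centered, one $b_j$ is identically $\frac12$. Its chart is the only one over $\psi'$ that maps into the domain of $(\phi',a_i)$, and the composition has last coordinate $a_i\circ\psi'$. Every chart over $\psi'$ maps into the domain of $(\phi',\theta_i)$. These compositions cut the interval between $a_{i-1}\circ\psi'$ and $a_i\circ\psi'$ at the points $\theta_i(\psi',b_j)$, and parametrize the pieces by $\theta_i(\psi',\eta_j)$. So $\cA\circ\cB$ is an atlas. The other claims are immediate.
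\end{proof}

For a chart $\phi:B\to I^n$ and a function $g$ on $I^n$, let $\phi^*g$ be $g\circ\phi$, regarded as a function on $I^n$ that does not depend on the coordinates that are fixed in $B$. For a collection $\cG$ of functions, put $\cA^*\cG=\{\phi^*g:\phi\in\cA,\ g\in\cG\}$. Then
\begin{equation}\label{eq:pull}
(\cA\circ\cB)^*\cG\subset\cB^*(\cA^*\cG).
\end{equation}

\subsection{The main result reformulated}
\begin{defn}
A continuous $g:I^{k+\ell}\to[-1,1]$ is an \emph{$(r,\ell)$-function} if $g(\lambda,\cdot)$ is an $r$-function for every $\lambda\in I^k$.
\end{defn}

\begin{thm}\label{thm:family}
Let $k,\ell\ge0$ and $n=k+\ell$.

\smallskip\noindent
$S_{\ell,k}$: Every controlled collection of subsets of $I^n$ has a compatible controlled centered atlas $\cA$ such that $\cA^*\{x_1,\dots,x_n\}$ consists of $(r,\ell)$-functions.

\smallskip\noindent
$F_{\ell,k}$: For every controlled collection $\cG$ of functions $I^n\to[-1,1]$ there is a controlled centered atlas $\cA$ such that $\cA^*\cG$ consists of $(r,\ell)$-functions.
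\end{thm}

A continuous pullback of an indicator function is constant. So by adding indicator functions to $\cG$, we can make the atlas in $F_{\ell,k}$ compatible with any controlled collection of sets. In particular $F_{\ell,k}$ implies $S_{\ell,k}$.

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:family}]
Apply $F_{\ell,0}$ to the coordinate functions, the indicator functions of the cells of $\Phi$, and the $f_{C,j}$ extended by zero. Here $s=\ell+N+N|J|$. This gives $F^*_\ell$, and the case $J=\emptyset$ gives $S^*_\ell$.
\end{proof}

\begin{rem}\label{rem:reduce}
By Lemma \ref{lem:compose} and \eqref{eq:pull}, in proving $F_{\ell,k}$ we may replace $\cG$ by its pullback under a controlled centered atlas, and we may do so $\format$ times. Pullback by $L_d$ multiplies derivatives of order $j$ by $d^{-j}$, and $L_d$ is controlled if $d\le\rcomp$. Hence a bound $A^{|\alpha|}$ on a derivative $\partial^\alpha g$, with $A\le\rcomp$, can be turned into the bound $1$.
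\end{rem}

We prove Theorem \ref{thm:family} by induction on $\ell$, for all $k$ at once.

\section{The steps \texorpdfstring{$F_{0,k}$ and $F_{\ell-1,k}\to S_{\ell,k}$}{F(0,k) and F(l-1,k) to S(l,k)}}\label{sec:S}

\begin{proof}[Proof of $F_{0,k}$]
Only continuity is required. By \#CD there is a controlled decomposition of $I^k$ compatible with the hyperplanes $\{x_i=\frac12\}$ and with smoothing partitions of all $g\in\cG$. Take its natural atlas.
\end{proof}

\begin{proof}[Proof of $F_{\ell-1,k}\to S_{\ell,k}$]
Choose a controlled decomposition $\Phi$ of $I^n$ compatible with the given sets and with the hyperplanes $\{x_i=\frac12\}$. On $I^{n-1}$, apply $F_{\ell-1,k}$ to the coordinates, the indicator functions of the cells of $\pi_{n-1}(\Phi)$, and the walls of $\Phi$ extended by zero. Stack $\Phi$ over the resulting atlas, with the affine choice.

The last coordinate of each chart is $a$ or $(1-t)a+tb$, where $a,b$ are $(r,\ell-1)$-functions. It is therefore continuous and $C^r$ in the last $\ell$ variables, and its derivatives of order at most $r$ in these variables are bounded by $2$. The other coordinates are already $(r,\ell)$-functions. Composing with $L_2$ finishes the proof.
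\end{proof}

\section{The step \texorpdfstring{$S_{\ell,k}+F_{\ell-1,k+1}\to F_{\ell,k}$}{S(l,k)+F(l-1,k+1) to F(l,k)}}\label{sec:F}

Put $m=\ell-1\ge0$, and write points of $I^n$ as $(\lambda,x,y)\in I^k\times I\times I^m$. We need the following lemma.

\begin{lem}\label{lem:measure}
Let $E_0\subset I$ be an open interval, and let $u:E_0\times I^m\to\R$ be a controlled $C^1$ function with $|u|\le A$ and $|\partial_{y_i}u|\le A$ for all $i$. Then for every $T>0$ the set
\[
E=\{x\in E_0:\ \sup_y|\partial_xu(x,y)|>T\}
\]
has measure at most $KA/T$. Here $K=\rcomp$ does not depend on $A$, $T$ or $E_0$.
\end{lem}
\begin{proof}
Sharp definable choice gives a controlled map $\gamma:E\to I^m$ with $|\partial_xu(x,\gamma(x))|>T$. Put $v(x)=u(x,\gamma(x))$. By Remark \ref{rem:mono}, up to a finite set, $E$ is a union of $\rcomp$ open intervals on which $v$ and all $\gamma_i$ are $C^1$ and monotone. On such an interval the chain rule gives
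\[
T<|v'|+A\sum_{i=1}^m|\gamma_i'|.
\]
By monotonicity, the integral of the right side over the interval is at most $2A+mA$. So the interval has length at most $(m+2)A/T$.
\end{proof}

\subsection{Reduction to smooth functions with bounded derivatives in \texorpdfstring{$y$}{y}}
We first arrange the following.
\begin{itemize}
\item[(P1)] Each $g\in\cG$ is continuous, $g(\lambda,\cdot,\cdot)$ is $C^r$ for every $\lambda$, and $|\partial_y^\beta g|\le1$ for $|\beta|\le r$.
\end{itemize}
By $F_{\ell-1,k+1}$ and Remark \ref{rem:reduce}, we may assume that $\cG$ consists of $(r,m)$-functions. Apply $S_{\ell,k}$ to the sets in smoothing partitions of all $g\in\cG$, and let $\psi$ be a chart of the resulting atlas.

On the image of $\psi$, each $g$ is the restriction of a $C^r$ function. Hence $\psi^*g$ is continuous, and it is $C^r$ in $(x,y)$. The first $k+1$ coordinates of $\psi$ do not depend on $y$. So the chain rule writes $\partial_y^\beta(\psi^*g)$ as a sum of at most $(\ell r)^{|\beta|}$ products of $y$-derivatives of $g$ and of $\psi$. Each factor is bounded by $1$. A linear subdivision now gives (P1).

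\subsection{Reduction to bounded derivatives of order one in \texorpdfstring{$x$}{x}}
Keeping (P1), we next arrange the following.
\begin{itemize}
\item[(P2)] $|\partial_x\partial_y^\beta g|\le1$ for $g\in\cG$ and $|\beta|\le r-1$.
\end{itemize}
The functions $u=\partial_y^\beta g$, with $g\in\cG$ and $|\beta|\le r-1$, form a controlled collection by Lemma \ref{lem:family}. By (P1), each $u(\lambda,\cdot,\cdot)$ satisfies the hypotheses of Lemma \ref{lem:measure} with $A=1$. Put
\[
M_u(\lambda,x)=\sup_y|\partial_xu(\lambda,x,y)|\in[0,\infty].
\]
For fixed $\lambda$, the set where $M_u=\infty$ is definable and has measure zero, so it is finite.

Choose a controlled map $\gamma_u:I^{k+1}\to I^m$ such that $|\partial_xu(\lambda,x,\gamma_u(\lambda,x))|\ge\frac12M_u(\lambda,x)$ wherever $M_u$ is finite. Put $v_u(\lambda,x)=u(\lambda,x,\gamma_u(\lambda,x))$. Let $\cH$ consist of the function $x$, all the $v_u$, all coordinates of the $\gamma_u$, and the negatives of all these functions. It is a controlled collection of functions $I^{k+1}\to[-1,1]$.

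By \#CD, choose a controlled decomposition $\Phi$ of $I^{k+1}$ compatible with
\begin{itemize}
\item the hyperplanes on which a coordinate equals $\frac12$;
\item smoothing partitions of all $h\in\cH$;
\item for all $h,\tilde h\in\cH$, the set where $\partial_xh$ and $\partial_x\tilde h$ exist and $\partial_xh\ge\partial_x\tilde h$.
\end{itemize}
Each of these sets involves at most two members of $\cH$, so the degrees do not depend on $s$.

Let $C=\Lambda\odot(a,b)$ be a band of $\Phi$. On $C$, all members of $\cH$ are continuous and are $C^r$ in $x$. One of them, $h_C$, satisfies
\[
\partial_xh_C=\max_{h\in\cH}|\partial_xh|\ge1\quad\text{throughout }C.
\]
The chain rule for $v_u$ gives, at the points of $C$ where $M_u$ is finite,
\begin{equation}\label{eq:dominate}
M_u\le2\Big(|\partial_xv_u|+\sum_{i=1}^m|\partial_x\gamma_{u,i}|\Big)\le2\ell\,\partial_xh_C.
\end{equation}
Let $h_C^-(\lambda)<h_C^+(\lambda)$ be the limits of $h_C(\lambda,\cdot)$ at the two ends of $(a(\lambda),b(\lambda))$. Define $\theta_C(\lambda,t)\in(a(\lambda),b(\lambda))$ by
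\[
h_C(\lambda,\theta_C(\lambda,t))=(1-t)h_C^-(\lambda)+t\,h_C^+(\lambda),\qquad t\in I.
\]
This function is controlled. For fixed $\lambda$ it is an increasing $C^r$ bijection onto $(a(\lambda),b(\lambda))$, and
\begin{equation}\label{eq:speed}
0<\partial_t\theta_C\le2/\partial_xh_C(\lambda,\theta_C).
\end{equation}

By $F_{0,k}$ there is a controlled atlas of $I^k$, refining $\pi_k(\Phi)$, under which all the $h_C^\pm$ (extended by zero) have continuous pullbacks. Stack $\Phi$ over it, using the functions $\theta_C(\phi(z),t)$. They are continuous by Remark \ref{rem:inverse}. We obtain a controlled centered atlas $\cB$ of $I^{k+1}$.

Pullback by $\cB\times L_2$ preserves (P1). For a chart of $\cB$ onto a graph, the pullbacks do not depend on the variable that replaces $x$. For a chart into a band $C$, \eqref{eq:dominate} and \eqref{eq:speed} give
\[
\big|\partial_t\big[u(\lambda,\theta_C(\lambda,t),y)\big]\big|\le4\ell.
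\]
For fixed $\lambda$ this holds for all but finitely many $t$, and hence for all $t$ by continuity. A further pullback by $L_{4\ell}$ gives (P2).

\subsection{Growth of the higher derivatives}
Assume (P1) and (P2). For $g\in\cG$, $j\ge1$ and $j+|\beta|\le r$, put
\[
M_{g,j,\beta}(\lambda,x)=\sup_y|\partial_x^j\partial_y^\beta g(\lambda,x,y)|\in[0,\infty].
\]
By Lemma \ref{lem:family}, the functions $1/(1+M_{g,j,\beta}):I^{k+1}\to[0,1]$ form a controlled collection. Choose a controlled decomposition $\Psi$ of $I^{k+1}$ compatible with their sets $Z(\cdot)$ from Remark \ref{rem:mono}, and with the hyperplanes on which a coordinate equals $\frac12$. The sets $Z(\cdot)$ have finite fibers, so they miss the bands of $\Psi$. Thus every $M_{g,j,\beta}$ is monotone on each fiber of each band.

Fix $K=\rcomp$, with $K\ge1$, such that Lemma \ref{lem:measure} holds for the restrictions of all $\partial_x^j\partial_y^\beta g(\lambda,\cdot,\cdot)$, $j+|\beta|<r$, to all sets $E_0\times I^m$.

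\begin{lem}\label{lem:growth}
Let $(a,b)$ be the fiber over $\lambda$ of a band of $\Psi$, and let $\delta(x)=\min(x-a,b-x)$. Then
\[
M_{g,j,\beta}(\lambda,x)\le\big(Kr/\delta(x)\big)^{j-1}\qquad\text{for all }x\in(a,b).
\]
\end{lem}
\begin{proof}
Fix $\rho>0$. We prove by induction on $j$, for all $|\beta|\le r-j$ at once, that
\begin{equation}\label{eq:growth}
M_{g,j,\beta}(\lambda,x)\le(K/\rho)^{j-1}\qquad\text{whenever }\delta(x)>(j-1)\rho.
\end{equation}
The lemma follows by taking $\rho=\delta(x)/r$.

The case $j=1$ is (P2). Assume \eqref{eq:growth} for $j$, and let $|\beta|\le r-j-1$ and $\delta(x)>j\rho$. On $E_0=(x-\rho,x+\rho)$ we have $\delta>(j-1)\rho$. So $u=\partial_x^j\partial_y^\beta g(\lambda,\cdot,\cdot)$ and all $\partial_{y_i}u$ are bounded on $E_0\times I^m$ by $A=(K/\rho)^{j-1}$.

Suppose that $M_{g,j+1,\beta}(\lambda,x)>T>0$. By monotonicity, the same inequality holds on one half of $E_0$. Lemma \ref{lem:measure} then gives $\rho\le KA/T$. Therefore $M_{g,j+1,\beta}(\lambda,x)\le KA/\rho=(K/\rho)^j$.
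\end{proof}

\subsection{The power substitution}
Cut each band $\Lambda\odot(a,b)$ of $\Psi$ along the graph of $(a+b)/2$. Put $w=(b-a)/2$, and parametrize the two halves by
\[
\theta^-(\lambda,t)=a+wt^r,\qquad\theta^+(\lambda,t)=b-w(1-t)^r.
\]
Stacking over the natural atlas of $\pi_k(\Psi)$ gives a controlled centered atlas $\cB'$ of $I^{k+1}$. Pullback by $\cB'\times L_2$ preserves (P1), so it remains to bound the derivatives that involve $t$. They vanish for charts onto graphs. By symmetry it is enough to treat $\theta=\theta^-$.

Fix $\lambda$. We have $\delta(\theta)=wt^r$, and $|\partial_t^i\theta|\le wr^it^{r-i}$ for $1\le i\le r$. Let $j\ge1$ and $j+|\beta|\le r$. Fa\`a di Bruno's formula gives
\[
\partial_t^j\partial_y^\beta\big[g(\lambda,\theta,y)\big]
=\sum_{P}\big(\partial_x^{|P|}\partial_y^\beta g\big)(\lambda,\theta,y)\prod_{Q\in P}\partial_t^{|Q|}\theta,
\]
where $P$ runs over the partitions of $\{1,\dots,j\}$. There are at most $r^j$ of them. By Lemma \ref{lem:growth}, a partition with $q$ blocks contributes at most
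\[
\Big(\frac{Kr}{wt^r}\Big)^{q-1}w^qr^jt^{rq-j}=(Kr)^{q-1}\,w\,r^j\,t^{r-j}\le(Kr^2)^j.
\]
So the derivative is bounded by $(Kr^3)^j$. Since $Kr^3=\rcomp$, a final linear subdivision turns all the pullbacks into $(r,\ell)$-functions. This proves $F_{\ell,k}$, and with it Theorems \ref{thm:family} and \ref{thm:main}. \qed

\begin{rem}
Sharp derivatives were used only in Lemmas \ref{lem:smooth} and \ref{lem:family}. Without that hypothesis these lemmas hold with format $O_{\cF,r}(1)$ and degree $\poly_{\cF,r}(D)$, and the proof above gives \cite[Theorem 1.19]{NZ}.
\end{rem}

\section{Passing to limits}\label{sec:limits}

For sets $X_i\subset\R^n$ and a closed set $A$, write $X_i\to A$ if $\dist(p,X_i)\to\dist(p,A)$ in $[0,\infty]$ for every $p$. This is Kuratowski convergence, and we use its standard properties \cite[Chapter 4]{RW}. It makes the closed subsets of $\R^n$ a compact metrizable space. It commutes with finite unions and products, and for nonempty sets in a fixed ball it is Hausdorff convergence. An increasing sequence tends to the closure of its union, and a decreasing sequence of closed sets tends to its intersection.

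Given $(\bS,\Omega)$, let $\cL_{\cF,D}$ be the collection of limits of sequences in $\Omega_{\cF,D}$. It is itself closed under limits. Theorem \ref{thm:pfaff} is a special case of the following.

\begin{thm}\label{thm:limits}
Let $(\bS,\Omega)$ be \#o-minimal with \#CD. Let $\bS'$ be an o-minimal expansion of the real field generated by sets that each lie in some $\cL_{\cF,D}$. Then $\bS'$ has a \#o-minimal filtration $\Omega'$ with \#CD, in which the $\bS'$-definable members of $\cL_{\cF,D}$ have format $\format$ and degree $\comp$. If $\Omega$ has sharp derivatives, then so does $\Omega'$.
\end{thm}

The idea of describing Pfaffian sets through limits is due to Charbonnel and Wilkie \cite{Wil99} and to Gabrielov \cite{Gab}. Exhaustion by restricted sets is used for $\R_{\exp}$ in \cite{Wilkie}. Here we take the o-minimality of $\bS'$ as known, and use it to bound the number of steps needed to form a complement.

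Until Section \ref{sec:limder}, \emph{controlled} refers to the bounds $\format$ and $\comp$, in whichever of $\Omega,\cL,\hO,\Omega'$ is under discussion. The bounds never depend on auxiliary parameters such as $i,\delta,\eta,M$.

\subsection{Operations on limits}
\begin{lem}\label{lem:L}
Let $A,B\in\cL_{\cF,D}$. The following sets are controlled in $\cL$.
\begin{enumerate}
\item The sets $A\times B$ and $A\cap B$.
\item The compact sets $\{p\in A:\dist(p,B)\ge\delta,\ |p|\le1/\delta\}$ for $\delta>0$, and the closure $\overline{A\setminus B}$.
\item If $A$ is compact, its coordinate projections and its relatively clopen subsets.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A_i\to A$ and $B_i\to B$ with $A_i,B_i\in\Omega_{\cF,D}$.

(1) Products commute with limits. For $\eta>0$, let $C_\eta$ be a subsequential limit of the controlled sets $\{\dist(\cdot,A_i)<\eta,\ \dist(\cdot,B_i)<\eta\}$. Then
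\[
A\cap B\subset C_\eta\subset\{\dist(\cdot,A)\le\eta,\ \dist(\cdot,B)\le\eta\}.
\]
Hence $C_\eta\to A\cap B$ as $\eta\to0$.

(2) A subsequential limit of the sets $\{\dist(\cdot,B_i)>\delta-\eta\}$ lies between $\{\dist(\cdot,B)\ge\delta\}$ and $\{\dist(\cdot,B)\ge\delta-\eta\}$. Letting $\eta\to0$ shows that $\{\dist(\cdot,B)\ge\delta\}$ is controlled. Intersect it with $A$ and a closed ball, using (1). As $\delta\to0$, the resulting sets tend to $\overline{A\setminus B}$.

(3) We may assume that $A$ is nonempty. After intersecting the $A_i$ with an open ball containing $A$, we have Hausdorff convergence, which commutes with projections. Now let $A=A'\sqcup A''$ with $A',A''$ nonempty and compact, at distance $3\eta$. For large $i$, the set $A_i$ lies within $\eta$ of $A$. Its part within $\eta$ of $A'$ is then a union of connected components of $A_i$, and it tends to $A'$. This part is a union of cells of any decomposition compatible with $A_i$, so it is controlled by \#CD.
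\end{proof}

\subsection{The filtration}
Let $\hO_{\cF,D}$ consist of the sets $Y=\bigcup_{\delta\in I}K_\delta$, where $\{K_\delta\}$ is an $\bS'$-definable family of compact members of $\cL_{\cF,D}$ that grow as $\delta$ decreases. We note two facts.
\begin{itemize}
\item[(a)] If $Y\in\hO_{\cF,D}$, then $\overline Y\in\cL_{\cF,D}$.
\item[(b)] If $A,B\in\cL_{\cF,D}$ are $\bS'$-definable, then $A$ and $A\setminus B$ are controlled in $\hO$, by Lemma \ref{lem:L}(2).
\end{itemize}

\begin{prop}\label{prop:ops}
A union of $t$ sets in $\hO_{\cF,D}$ is in $\hO_{\cF,tD}$. If $Y,Y'\subset\R^n$ are in $\hO_{\cF,D}$, then the sets $Y\cap Y'$, $Y\times\R$, $\R\times Y$, $\pi_{n-1}(Y)$, $\R^n\setminus Y$ and all connected components of $Y$ are controlled in $\hO$. If $n=1$, then $Y$ has at most $P_\cF(D)$ components.
\end{prop}
\begin{proof}
For unions, intersections and projections, apply the operation to the sets $K_\delta$ and use Lemma \ref{lem:L}. For products, multiply $K_\delta$ by $[-1/\delta,1/\delta]$. A component $Y^\circ$ is definable and clopen in $Y$, so Lemma \ref{lem:L}(3) applies to $K_\delta\cap Y^\circ$. For subsets of $\R$, a bound on the number of components passes to limits and to increasing unions.

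It remains to treat the complement. Let $Z\subset\R^n$ be nonempty, closed, $\bS'$-definable and controlled in $\cL$. Put
\[
E=\bigcap_\delta\overline{Z\setminus K_\delta},\qquad Z'=\overline{E\cap Y}.
\]
Both sets are $\bS'$-definable. They are the limits of $\overline{Z\setminus K_\delta}$ and of $E\cap K_\delta$ as $\delta\to0$, so they are controlled in $\cL$. Since $Z\setminus Y\subset E\subset Z$, we have
\begin{equation}\label{eq:complement}
Z\setminus Y=(E\setminus Z')\cup(Z'\setminus Y).
\end{equation}

We claim that $\dim Z'<\dim Z$. Otherwise $\dim(E\cap Y)=\dim Z$, and by o-minimality $E\cap Y$ contains a nonempty relatively open subset $V$ of $Z$ \cite[Chapter 4]{tame}. The locally compact space $V$ is covered by the closed sets $K_{1/i}$. By Baire's theorem, some $K_{1/i}$ contains a nonempty open subset of $V$. This subset misses $\overline{Z\setminus K_{1/i}}$, which contradicts $V\subset E$.

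Start from $Z=\R^n$, and apply \eqref{eq:complement} repeatedly with $Z'$ in place of $Z$. After at most $n+1$ rounds, $Z'$ is empty. So $\R^n\setminus Y$ is a union of at most $n+1$ sets $E\setminus Z'$, each controlled by (b).
\end{proof}

By (b), $\hO$ contains the algebraic sets and the generators of $\bS'$. By the proposition, it therefore exhausts $\bS'$.

Let $\Omega'$ be the smallest FD-filtration that contains $\hO$ and satisfies axioms (2)--(4) of Definition \ref{def:sharp}. A member of $\Omega'_{\cF,D}$ is a union of at most $D$ sets. Each of these is in $\hO_{\cF,D}$, or is the zero set of a polynomial of degree at most $D$, or comes by a single operation from at most $D$ members of $\Omega'_{\cF-1,D}$. Write intersections as complements of unions of complements. Proposition \ref{prop:ops} and induction on $\cF$ then give
\[
\hO_{\cF,D}\subset\Omega'_{\cF,D}\subset\hO_{\format,\comp}.
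\]
Thus $(\bS',\Omega')$ is \#o-minimal, and components of controlled sets are controlled. Moreover, by (a) and (b), a closed $\bS'$-definable set is controlled in $\Omega'$ if and only if it is controlled in $\cL$.

\subsection{Sharp cylindrical decomposition}
That control of components yields \#CD is the idea of \cite{BV,Sharp}. We include the argument, which is an induction on the ambient dimension starting from the point $I^0$.

Let $X_1,\dots,X_s\subset I^{n+1}$ be in $\Omega'_{\cF,D}$. Let $Y_i\subset I^n\times[0,1]$ be the set whose fiber over $z$ consists of $0$, $1$ and the boundary points of $(X_i)_z$. It is controlled, and its fibers have $\comp$ points. Call a cell $C\subset I^n$ \emph{ready} if, for all $i,j$, the part of $Y_i\cup Y_j$ over $C$ is a disjoint union of graphs of continuous functions on $C$. A cell contained in a ready cell is ready.

For a cell $C$, call $z\in C$ \emph{$(i,j)$-regular} if, on a neighborhood of $z$ in $C$, the fiber of $Y_i\cup Y_j$ is continuous in the Hausdorff metric and the gaps between its points have a positive lower bound. The non-regular points form a controlled set. By ordinary cell decomposition, it has dimension less than $\dim C$. A cell inside $C$ whose points are regular for all $i,j$ is ready, because it is connected and the fibers have locally constant cardinality.

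Begin with the single cell $I^n$. By \#CD in $I^n$, refine the current decomposition so that it is compatible with the non-regular sets of all its cells that are not ready. This lowers the largest dimension of a cell that is not ready. After $n+1$ rounds we have $\poly_\cF(D,s)$ controlled cells, all ready.

Over each of them, the graphs that form $Y_i$ are components of a controlled set, so they are controlled. Any two of the graphs, for any two indices, are equal or disjoint. They therefore cut $I^{n+1}$ into $\poly_\cF(D,s)$ controlled cells $W$. Each fiber of $W$ lies inside or outside each $X_i$. Refining the base once more, compatibly with all the sets $\pi_n(W\cap X_i)$, gives the required decomposition.

\subsection{Sharp derivatives}\label{sec:limder}
Now suppose that $\Omega$ has sharp derivatives. Let $f:\R^n\to\R$ be in $\Omega'_{\cF,D}$, and let $r\in\N$. \emph{Controlled} again allows degree $\rcomp$. Let $U_j$ be the largest open set on which $f$ is $C^j$; it is dense. For $|\beta|\le r$, let $G_\beta$ be the closure of the graph of $\partial^\beta f|_{U_r}$.

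It suffices to show that each $G_\beta$ is controlled in $\cL$. Indeed, $G_\beta$ is then controlled in $\Omega'$. So is the largest open set $V\subset U_0$ over which every $G_\beta$ is the graph of a continuous function $g_\beta$, since there are at most $(r+1)^n$ indices $\beta$. Clearly $U_r\subset V$, and $g_0=f$ on $V$. For $|\beta|<r$, the identity $\partial_ig_\beta=g_{\beta+e_i}$ holds on $U_r$. It therefore holds at all but finitely many points of $V$ on almost every line in the direction $e_i$. By integration and continuity it holds on all of $V$. Thus $V=U_r$, and $\partial^\beta f|_{U_r}=G_\beta\cap(V\times\R)$ is controlled.

\smallskip
\emph{Approximating $f$.} Let $Q_i=\{x:|x|\le i,\ \dist(x,\R^n\setminus U_0)\ge1/i\}$, for $i$ large. The graph $\Gamma_i$ of $f|_{Q_i}$ is compact and controlled in $\Omega'$, hence in $\cL$. So for any $\eta_i>0$ there is a set $A_i$, controlled in $\Omega$, at Hausdorff distance less than $\eta_i$ from $\Gamma_i$. Put
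\[
f_i(x)=\inf\{y:\dist((x,y),A_i)<\eta_i\},
\]
defined on the open set $V_i\supset Q_i$ where such $y$ exist. The function $f_i$ is controlled in $\Omega$, and its graph lies within $2\eta_i$ of $\Gamma_i$. Since $f$ is uniformly continuous on $Q_{i+1}$, we can choose $\eta_i$ so small that $V_i\subset Q_{i+1}$ and $|f_i-f|\le1/i$ on $V_i$.

For $M\in\N$, let $W_{i,M}$ be the set of $x$ such that, on the ball of radius $1/M$ about $x$, the function $f_i$ is defined and $C^{r+1}$ with all derivatives of order at most $r+1$ bounded by $M$. By sharp derivatives in $\Omega$, the graph of $\partial^\beta f_i|_{W_{i,M}}$ is controlled. Let $G_{\beta,M}$ be a subsequential limit of these graphs as $i\to\infty$. We show that $G_{\beta,M}\to G_\beta$ as $M\to\infty$.

\smallskip
\emph{The inclusion $G_{\beta,M}\subset G_\beta$.} Suppose that points $x_i\in W_{i,M}$ tend to $x$ along a subsequence. On the ball of radius $1/(2M)$ about $x$, the $f_i$ are eventually bounded in $C^{r+1}$, and they tend uniformly to $f$. By the Arzel\`a--Ascoli theorem they converge in $C^r$. Hence $x\in U_r$ and $\partial^\beta f_i(x_i)\to\partial^\beta f(x)$.

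\smallskip
\emph{Density.} Let $Q\subset U_r$ be a closed cube. We claim that $W_{i,M}$ meets $Q$ whenever $i$ and $M$ exceed some constant. This constant need not be controlled. After rescaling, we may assume that $Q=[0,1]^n$ and that $|f_i|\le1$ on $Q$ for large $i$.

Apply $F_{n,0}$ in $(\bS,\Omega)$, with $r+1$ in place of $r$, to $f_i$ and the coordinate functions. The number of charts is at most some $N$ independent of $i$. So there is a chart $\phi:I^n\to I^n$ whose image has volume at least $1/N$, and $\phi$ and $f_i\circ\phi$ are $(r+1)$-maps. Since $\phi$ is triangular, $0\le\det d\phi\le1$. The points within $1/(4nN)$ of the boundary of the cube have volume at most $1/(2N)$. Hence $\det d\phi(z)\ge1/(2N)$ at some point $z$ at distance at least $1/(4nN)$ from the boundary.

By the inverse function theorem, $\phi^{-1}$ is $C^{r+1}$ on a ball about $\phi(z)$. The radius of this ball and the bounds on the derivatives of $\phi^{-1}$ depend only on $n,r,N$. The same is then true of $f_i=(f_i\circ\phi)\circ\phi^{-1}$, which proves the claim.

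Since $|\partial^\beta f_i|\le M$ on $W_{i,M}$, compactness shows that $G_{\beta,M}$ has a point over $Q$ for all large $M$. By the inclusion above, this point is on the graph of $\partial^\beta f$. The cube $Q\subset U_r$ was arbitrary, so $G_{\beta,M}\to G_\beta$. Therefore $G_\beta$ is controlled in $\cL$, and Theorem \ref{thm:limits} is proved. \qed

\subsection{Proof of Theorem \ref{thm:pfaff}}
Take $\bS=\rPf$ with the filtration of \cite{BV}. It is \#o-minimal with \#CD and sharp derivatives \cite[Section 3]{Wilkie}. In it, a restricted Pfaffian function of complexity $(\cF,D)$ has format $\format$ and degree $\comp$, independently of the box on which it is defined.

Let $f:B\to\R$ be a Pfaffian function of complexity $(\cF,D)$, with graph $\Gamma$. Exhaust $B$ by an increasing sequence of boxes with compact closure in $B$. The graphs of the restrictions of $f$ to these boxes tend to $\overline\Gamma$, so $\overline\Gamma\in\cL_{\format,\comp}$. Also $\Gamma=\overline\Gamma\cap(B\times\R)$.

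Thus $\bS'$ is generated by the closures of the graphs of its generators. It is o-minimal, being a reduct of $\Pf$. Theorem \ref{thm:limits} now gives all the assertions. \qed

\end{document}
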